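\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
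\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\codim}{codim}

\title{On noncommutative resolutions of nilpotent orbit covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simple complex group with nilpotent cone $\mathcal{N}$. Each pseudo-Levi subgroup of the Langlands dual group defines a covering of $\mathcal{N}$ by locally closed pieces, generalizing the special pieces. We prove, uniformly in all types, that over every such piece the affinization $\Spec(\mathbb{C}[\widetilde{\mathbb{O}}])$ of a suitable cover of the dense orbit has a twisted noncommutative crepant resolution. We count its simple modules in terms of Springer representations. The smallest piece is a whole orbit closure. In this case we obtain noncommutative resolutions of many $\mathbb{Q}$-factorial terminal singularities, and a coherent description of the Iwahori constructible sheaves on every partial affine flag variety of the dual group.
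\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply connected simple group over $\CC$, $\fg$ its Lie algebra, and $G^\vee$ the Langlands dual group. Consider a nilpotent orbit $\OO\subset\fg$ and a connected $G$-equivariant cover $\widetilde{\OO}$ of $\OO$. The affinization $X=\Spec(\CC[\widetilde{\OO}])$ is a conical symplectic singularity. Its $\QQ$-factorial terminalizations come from birational induction, see \cite{Los, Mat}. They are smooth only when they have the form $T^*(G/P)$, as Fu \cite{Fu} first showed for orbits. For a birationally rigid cover $X$ is its own terminalization, so crepant birational geometry does nothing to improve its singularities.

Two kinds of results describe these singularities. The first concerns small codimension. For classical $\fg$, Kraft and Procesi \cite{KP82} found the slices to the codimension $2$ orbits of $\overline{\OO}$, and Matvieievskyi \cite{Mat} found the corresponding slices in $X$, together with their symmetries. The second concerns the special piece of a special orbit $\OO$, that is, the complement in $\overline{\OO}$ of the closures of all smaller special orbits. Lusztig \cite{Lus97} conjectured that a special piece is a quotient of a smooth variety by a finite group. We refer to \cite{KP89} for the classical types and to \cite{FJLS, JLSY} for the exceptional ones. These works proceed type by type, and the conjecture says nothing about the closure of a non-special orbit.

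The goal of this paper is to show that a noncommutative form of smoothness holds much more generally, for a reason that does not depend on the type. We attach pieces of the nilpotent cone to every pseudo-Levi subgroup of $G^\vee$. The group $G^\vee$ itself gives the special pieces, and every nilpotent orbit is dense in some piece. Theorem \ref{main} constructs, over each piece, a twisted noncommutative crepant resolution in the sense of Van den Bergh \cite{VdB}. Theorem \ref{parahoric} treats the smallest piece, which is a whole orbit closure. For a Levi subgroup this is the situation of $T^*(G/P)$. Other pseudo-Levi subgroups give rigid orbits such as $3A_1$ and $4A_1$ in $E_8$, and the resolution takes the place of $T^*(G/P)$ in the Langlands dual description of a parahoric subgroup.

The key idea is to apply Bezrukavnikov's equivalence \cite{Bez16} to the simple perverse sheaf of a Duflo involution that lies in a \emph{finite} parabolic subgroup of the affine Weyl group. The result is a complex of bimodules over the noncommutative Springer resolution $\cA$ of \cite{BM}. Over the piece, Lusztig's $a$-function forces it to be a shift of a Cohen--Macaulay quotient algebra of $\cA$. The hard Lefschetz theorem then shows that this algebra has finite global dimension.

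Let us mention the closest earlier work. For parahoric subgroups that come from parabolic subgroups of $G^\vee$, a coherent description in terms of $T^*(G/P)$ was conjectured in \cite{Bez16} and proved by Bezrukavnikov and Losev \cite{BL}. Duflo involutions are treated as algebra objects of cell quotients in the $2$-representation theory of Soergel bimodules, see \cite{MMMTZ}. Our use of hard Lefschetz is Deligne's splitting argument \cite{Del}. For the minimal orbits of types $B$, $F_4$ and $G_2$, crepant categorical resolutions can also be obtained from Lefschetz decompositions of the adjoint varieties, see \cite{Kuz, Smi} and the references there.

The paper is organized as follows. In Section \ref{cells} we define the pieces and state the results. In Section \ref{hecke} we collect the known facts about the affine Hecke category that we use. In Section \ref{construct} we construct the resolution. In Section \ref{sing} we count its simple modules, and deduce a smoothness criterion for $X$ and a formula for its partial Namikawa spaces. In Section \ref{dual} we prove Theorem \ref{parahoric} and comment on symplectic duality.

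\section{Nilpotent orbits and cells in affine Weyl groups}\label{cells}

\subsection{Cells corresponding to nilpotent orbits}
Let $\cN\subset\fg$ be the nilpotent cone and $W$ the Weyl group. Let $W^{aff}\subset W^{ext}$ be the semidirect products of $W$ with the root lattice and the weight lattice of $G$. The simple reflections of $W^{aff}$ correspond to the nodes of the extended Dynkin diagram of $G^\vee$. We order two-sided cells so that the cell of the identity is the largest, and write $a$ for Lusztig's $a$-function.

\begin{prop}\label{bijection}\cite[Theorem 4.8]{Lus89}, \cite[Theorem 4]{Bez09}
There is an order preserving bijection between the two-sided cells of $W^{ext}$ and the nilpotent orbits in $\fg$. If $\OO_w$ corresponds to the cell of $w$, then $\codim_{\cN}\OO_w=2a(w)$. Every two-sided cell meets a finite standard parabolic subgroup of $W^{aff}$.
\end{prop}

For $x\in\cN$ let $\cB_x$ be the Springer fiber, and $A(x)$ the component group of $Z_G(x)$. The group $W\times A(x)$ acts on $H^*(\cB_x)=H^*(\cB_x,\CC)$. We normalize the action so that $H^0$ is trivial. The Springer representation of the orbit $\OO=Gx$ is $E_{\OO}=H^{top}(\cB_x)^{A(x)}$.

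\subsection{Pieces}
Let $J$ be a proper subset of the set of simple reflections of $W^{aff}$. It generates a finite group $W_J$ with longest element $w_J$. The projection to $W$ identifies $W_J$ with the Weyl group of a pseudo-Levi subgroup $L_J^\vee\subset G^\vee$. We use this projection to restrict representations from $W$ to $W_J$.

Let $\bc$ be a two-sided cell of $W_J$. It lies in one two-sided cell of $W^{ext}$, and so gives an orbit $\OO_\bc$. The $a$-functions of $W_J$ and $W^{ext}$ agree. If $\bc'<\bc$ are cells of $W_J$, then $a(\bc')>a(\bc)$, so $\OO_{\bc'}$ lies in the boundary $\partial\OO_\bc$. Set
\[
U_\bc=\cN\setminus\bigcup_{\bc'<\bc}\overline{\OO}_{\bc'},\qquad P_\bc=\overline{\OO}_\bc\cap U_\bc ,
\]
where the union runs over cells of $W_J$ only. We call $P_\bc$ a \emph{$J$-special piece}. For fixed $J$ these pieces cover $\cN$. If $W_J=W$, they are the special pieces. If $\bc=\{w_J\}$, then $P_\bc=\overline{\OO}_\bc$.

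For a left cell $\sigma\subset W_J$ we write $[\sigma]$ for its cell representation. It is trivial for $\sigma=\{1\}$, and is the sign representation for $\sigma=\{w_J\}$.

\subsection{Noncommutative crepant resolutions}
Let $Y$ be a normal Gorenstein variety. A \emph{twisted noncommutative crepant resolution} of $Y$ is a coherent sheaf of algebras $\Lambda$ with center $\cO_Y$ such that
\begin{itemize}
\item $\Lambda$ is an Azumaya algebra outside a subset of codimension at least $2$;
\item $\Lambda$ is a maximal Cohen--Macaulay $\cO_Y$-module;
\item for every point $\mathfrak p$ of $Y$ the global dimension of $\Lambda_{\mathfrak p}$ is $\dim\cO_{Y,\mathfrak p}$.
\end{itemize}
Given the second condition, it is enough to check the inequality $\le$ in the third. If $\Lambda=\mathcal{E}nd(M)$ for a reflexive sheaf $M$, one omits the word ``twisted''.

\subsection{Main results}
Let $\cA$ be the noncommutative Springer resolution. It is a $G$-equivariant noncommutative crepant resolution of $\cN$, which we recall in Section \ref{ncspringer}.

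\begin{theorem}\label{main}
Let $\bc$ be a two-sided cell of $W_J$, and $\sigma\subset\bc$ a left cell. There are a connected $G$-equivariant cover $\widetilde{\OO}_\sigma$ of $\OO_\bc$ and a $G$-equivariant quotient algebra $\Lambda_\sigma$ of $\cA|_{U_\bc}$ with the following properties.

(a) $\Lambda_\sigma$ is a twisted noncommutative crepant resolution of the preimage of $P_\bc$ in $\Spec(\CC[\widetilde{\OO}_\sigma])$. It is an Azumaya algebra over $\widetilde{\OO}_\sigma$.

(b) For $x\in P_\bc$, the permutation representation of $A(x)$ on the set of simple $\Lambda_\sigma$-modules supported at $x$ is isomorphic to $\Hom_{W_J}([\sigma],H^*(\cB_x))$.
\end{theorem}

For $x\in\OO_\bc$ the set in (b) is the fiber of the cover, so (b) computes its degree and its permutation character.

For $\sigma=\bc=\{w_J\}$ we write $\OO_J$, $\widetilde{\OO}_J$ and $\Lambda_J$. Let $I$ be an Iwahori subgroup of the loop group of $G^\vee$, $I^0$ its pro-unipotent radical, and $\Fl_J$ the partial affine flag variety of type $J$. Let $\cA_\fg$ be the noncommutative Grothendieck resolution, also recalled in Section \ref{ncspringer}.

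\begin{theorem}\label{parahoric}
Let $J$ be any proper subset of the set of simple reflections of $W^{aff}$.

(a) $\Lambda_J$ is a twisted noncommutative crepant resolution of the whole variety $\Spec(\CC[\widetilde{\OO}_J])$. This variety has dimension $\dim G^\vee/L_J^\vee$, and $\Lambda_J$ has $|W|/|W_J|$ simple modules supported at $0$.

(b) There is an equivalence of triangulated categories
\[
D^b_{I^0}(\Fl_J)\simeq D^b\big(\cA_\fg\otimes_{\CC[\fg]}\Lambda_J^{\op}\text{-}\mathrm{mod}^G\big).
\]
\end{theorem}

\begin{example}
In the following cases the orbit $\OO_J$ is determined by its dimension.
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
$G$ & $L_J^\vee$ & $\OO_J$ & $\dim\OO_J$ & simple modules at $0$\\
\hline
$B_n$ & $C_{n-1}+C_1$ & minimal & $4n-4$ & $n$\\
$G_2$ & $A_2$ & $A_1$ & $6$ & $2$\\
$F_4$ & $B_4$ & $A_1$ & $16$ & $3$\\
$E_6$ & $A_5+A_1$ & $3A_1$ & $40$ & $36$\\
$E_7$ & $A_7$ & $4A_1$ & $70$ & $72$\\
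$E_8$ & $E_7+A_1$ & $3A_1$ & $112$ & $120$\\
$E_8$ & $D_8$ & $4A_1$ & $128$ & $135$\\
\hline
\end{tabular}
\end{center}
The center of $G$ acts on $\cA$ by inner automorphisms, so our covers are always equivariant for the adjoint group. For the orbits in the table this gives $\widetilde{\OO}_J=\OO_J$. All of them are rigid, so $\Spec(\CC[\OO_J])$ is $\QQ$-factorial and terminal, and has no crepant resolution.
\end{example}

We say that $\sigma$ is \emph{split} if the restriction of $\Lambda_\sigma$ to $\widetilde{\OO}_\sigma$ is the endomorphism algebra of an equivariant vector bundle. In this case the resolution is untwisted. This holds, for example, when the reductive part of the stabilizer of a point of $\widetilde{\OO}_\sigma$ is connected, semisimple and simply connected. We have the following corollary about the commutative geometry of the cover.

\begin{cor}\label{geometry}
Suppose that $\sigma\subset\bc$ is split. Set $X=\Spec(\CC[\widetilde{\OO}_\sigma])$ and $a=a(\bc)$, and let $x\in P_\bc$.

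(a) $X$ is smooth at all points over $x$ if and only if $\Hom_{W_J}([\sigma],H^i(\cB_x))=0$ for all $i>2a$.

(b) Assume that $\OO'=Gx$ has codimension $2$ in $\overline{\OO}_\bc$. For $y\in X$ over $x$, let $\widetilde{\Sigma}_y$ be the minimal resolution of the two-dimensional slice at $y$. Then
\[
\bigoplus_y H^2(\widetilde{\Sigma}_y,\CC)\simeq\Hom_{W_J}([\sigma],H^{2a+2}(\cB_x))
\]
as representations of $A(x)$. In particular, the sum of the partial Namikawa spaces of the leaves over $\OO'$ has dimension $\dim\Hom_{W_J}([\sigma],E_{\OO'})$.
\end{cor}

\begin{rmk}
We do not claim that every left cell is split, or that Theorem \ref{parahoric} lists all covers whose affinization has a noncommutative crepant resolution. For $W_J=W$, Theorem \ref{main} is a noncommutative counterpart of Lusztig's conjecture, and not a new proof of it.
\end{rmk}

\section{Generalities on the affine Hecke category}\label{hecke}

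\subsection{Convolution}
Let $\Fl$ be the affine flag variety of $G^\vee$, and $\cH=D^b_I(\Fl)$ the $I$-equivariant constructible derived category. We identify its field of coefficients with $\CC$. It is monoidal under convolution, with unit $\delta=\IC_1$. Its simple perverse sheaves $\IC_w$ are indexed by $w\in W^{ext}$.

Let $\bc$ be a two-sided cell of $W_J$, $a=a(\bc)$, and let $d$ be the Duflo involution of a left cell $\sigma\subset\bc$. We use the following standard facts.

\begin{itemize}
\item[(H1)] We have $\IC_w*\IC_y\simeq\bigoplus_{z,i}\IC_z[i]^{\oplus h^i_{w,y,z}}$ with $h^i_{w,y,z}=h^{-i}_{w,y,z}$. The two-sided cell of any $z$ that occurs is less than or equal to those of $w$ and $y$. If $w,y\in W_J$, then $z\in W_J$, and the same inequalities hold in $W_J$.

\item[(H2)] $\IC_{w^{-1}}$ is both a left and a right dual of $\IC_w$.

\item[(H3)] Let $z\in\bc$. Then $h^i_{w,y,z}=0$ for $|i|>a$. For $y\in\sigma$ we have $h^a_{y,d,z}=\delta_{y,z}$ and $h^a_{d,y^{-1},z}=\delta_{y^{-1},z}$. If $w\in W_J$, $y\in\sigma$ and $h^i_{w,y,z}\ne0$, then $z\in\sigma$.

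\item[(H4)] $\Hom_\cH(\delta,\IC_z[i])=0$ for $i<a(z)$.

\item[(H5)] There is $\eta\in\Hom_\cH(\delta,\delta[2])=H^2_I(pt)$ such that, for $w,y\in W_J$ and $i\ge0$, the map $(1*\eta*1)^i$ induces an isomorphism ${}^pH^{-i}(\IC_w*\IC_y)\to{}^pH^{i}(\IC_w*\IC_y)$.
\end{itemize}

Here (H1) is the decomposition theorem together with Verdier duality. Property (H3) consists of the definition of the $a$-function and basic properties of the asymptotic Hecke algebra, see \cite[Chapters 13--15, 18]{Lus03}. The costalk of $\IC_z$ at the base point starts in degree $\Delta(z)=\ell(z)-2\deg P_{1,z}$, so (H4) follows from the inequality $a(z)\le\Delta(z)$ of loc.\ cit. Property (H5) is the relative hard Lefschetz theorem for the convolution map, see \cite[Th\'eor\`eme 5.4.10]{BBD} and \cite{EW}.

\subsection{The noncommutative Springer resolution}\label{ncspringer}
Let $\widetilde{\cN}\subset\widetilde{\fg}$ be the Springer and Grothendieck resolutions. Bezrukavnikov and Mirkovi\'c \cite{BM} constructed a $G$-equivariant tilting generator $\mathcal E$ on $\widetilde{\fg}$ whose restriction to $\widetilde{\cN}$ is also a tilting generator. Let $\cA_\fg$ and $\cA$ be the corresponding algebras. The algebra $\cA_\fg$ is a projective $\CC[\fg]$-module. The algebra $\cA$ is a maximal Cohen--Macaulay $\CC[\cN]$-module, and $\cA_{\mathfrak p}$ has global dimension $\hgt\mathfrak p$ for every prime $\mathfrak p\subset\CC[\cN]$.

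For a $G$-stable open subset $V\subset\cN$, let $\cD(V)$ be the derived category of $G$-equivariant dg-modules over $(\cA\otimes^L_{\CC[\fg]}\cA^{\op})|_V$ with bounded coherent cohomology. It is monoidal under $\otimes^L_\cA$, which we abbreviate to $\star$. Restriction to a smaller open subset is a monoidal functor. The heart of the standard $t$-structure consists of equivariant coherent $\cA$-bimodules on $V$ on which $\cO_V$ acts centrally. We simply call them bimodules. All degrees below refer to this $t$-structure.

The following theorem is due to Bezrukavnikov \cite[Theorems 1, 54, 55]{Bez16}. See also \cite[Section 6.2]{BM} and \cite{BL} for the formulation in terms of $\cA$.

\begin{theorem}\label{bez}
There is a monoidal triangulated equivalence $\Psi:\cH\to\cD(\cN)$ with the following properties.

(i) The complex $B_w=\Psi(\IC_w)$ is supported on $\overline{\OO}_w$. Its restriction to $\cN\setminus\partial\OO_w$ is $L_w[-a(w)]$, where $L_w$ is a simple bimodule supported on $\OO_w$. Every simple bimodule on a nilpotent orbit is one of the $L_w$.

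(ii) There is an equivalence $D^b_{I^0}(\Fl)\simeq D^b(\cA_\fg\otimes_{\CC[\fg]}\cA^{\op}\text{-}\mathrm{mod}^G)$ of right module categories, where $\mathcal K\in\cH$ acts on the target by $\bullet\otimes^L_\cA\Psi(\mathcal K)$.
\end{theorem}

We also need the action on Grothendieck groups. Identify $K_0(\cH)\otimes\CC$ with $\CC[W^{ext}]$ so that $w$ is the class of the standard perverse sheaf. The class of $\IC_w$ is then the signed Kazhdan--Lusztig element $C_w$; for example, $C_s=s-1$. Let $K(x)$ be the complexified Grothendieck group of finite length $\cA$-modules supported at $x\in\cN$. The element $C_w$ acts on it by $B_w\otimes^L_\cA\bullet$.

The tilting equivalence and the Chern character give $K(x)\simeq K_0(\cB_x)\otimes\CC\simeq H_*(\cB_x)$, see \cite{DLP}. The weight lattice acts unipotently, by line bundles. On the associated graded space for the filtration by degree, $W$ acts by the Springer action, see \cite[Chapters 5, 7]{CG}. Since $W_J$ is finite, we get
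\begin{equation}\label{springer}
K(x)\simeq H_*(\cB_x)\quad\text{as representations of }W_J\times A(x).
\end{equation}

\section{Constructing the resolution}\label{construct}

We keep the notation $J$, $\bc$, $\sigma$, $d$ and $a$, and write $\OO$, $U$, $P$ for $\OO_\bc$, $U_\bc$, $P_\bc$. In this section all objects are restricted to $U$. By Theorem \ref{bez}(i), $B_z$ vanishes on $U$ for each $z\in W_J$ in a cell smaller than $\bc$. So (H1) and (H3) give
\begin{equation}\label{product}
B_w\star B_y\simeq\bigoplus_{z\in\bc,\ |i|\le a}B_z[i]^{\oplus h^i_{w,y,z}}\qquad\text{for }w,y\in\bc.
\end{equation}
We first use \eqref{product} to show that each $B_w$ is concentrated in one degree. Then we identify $B_d[a]$ with a quotient of $\cA$, and compute its global dimension.

\subsection{The Cohen--Macaulay property}
Fix an orbit $\OO'\subset P$, and work on the open set $U\setminus\partial\OO'$, where $\OO'$ is closed. Let $L=L_y$ be a simple bimodule on $\OO'$. Every summand $\IC_z$ of $\IC_w*\IC_y$ has $\OO_z\subset\overline{\OO}{}'$. Either $B_z$ vanishes on our open set, or $\OO_z=\OO'$ and $a(z)=a(y)$. Thus (H1) implies the following.
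\begin{itemize}
\item[$(*)$] $B_w\star L$ is a direct sum of shifts of simple bimodules on $\OO'$, and $H^i(B_w\star L)\simeq H^{-i}(B_w\star L)$.
\end{itemize}

\begin{lemma}\label{amplitude}
Let $w\in\bc$, and let $L$ be a simple bimodule on $\OO'$. Then $H^i(B_w\star L)=0$ for $|i|>a$.
\end{lemma}

\begin{proof}
Let $t$ be the largest degree in which some $B_w\star L$ has cohomology, as $w$ runs over $\bc$ and $L$ over the simple bimodules on $\OO'$. It exists because $\bc$ is finite and each $B_w$ is bounded. Choose $w$, $L$ and a simple bimodule $L'$ such that $L'[-t]$ is a summand of $B_w\star L$. By (H2),
\[
\Hom(L,B_{w^{-1}}\star L'[-t])\simeq\Hom(B_w\star L,L'[-t])\ne0.
\]
Hence $B_{w^{-1}}\star L'$ has cohomology in some degree $\le -t$. By $(*)$, it also has cohomology in some degree $\ge t$. So $B_{w^{-1}}\star B_w\star L$, which contains $B_{w^{-1}}\star L'[-t]$ as a summand, has cohomology in some degree $\ge 2t$.

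On the other hand, $w^{-1}\in\bc$, so by \eqref{product} this complex lives in degrees $\le t+a$. Therefore $t\le a$. The lower bound follows from $(*)$.
\end{proof}

Let $\overline{\cA}$ be the quotient of $\cA|_{\OO'}$ by its radical. It is an equivariant bundle of semisimple algebras on $\OO'$, and so is a direct sum of simple bimodules. If $\mathfrak p$ is the generic point of $\OO'$, then $\overline{\cA}_{\mathfrak p}$ is the quotient of $\cA_{\mathfrak p}$ by its Jacobson radical.

\begin{prop}\label{CM}
For $w\in\bc$ we have $B_w\simeq K_w[-a]$ on $U$, where $K_w$ is a bimodule which is a Cohen--Macaulay $\cO_U$-module with support $P$.
\end{prop}

\begin{proof}
Let $\mathfrak p$ be the generic point of an orbit $\OO'\subset P$. By Lemma \ref{amplitude}, $(B_w\star\overline{\cA})_{\mathfrak p}$ lives in degrees $[-a,a]$. So near $\mathfrak p$, as a complex of right $\cA$-modules, $B_w$ is quasi-isomorphic to a complex of finitely generated projective modules
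\[
0\to Q^{-a}\to\ldots\to Q^{a}\to0.
\]
The set of points of $U$ near which this holds is open and $G$-stable. It contains $U\setminus P$ and meets every orbit in $P$, so it is all of $U$.

The modules $Q^i$ are maximal Cohen--Macaulay on $\cN$. The complex has length $2a$, and its cohomology is supported on $P$, which has codimension $2a$. Suppose that $\bigoplus_{i<a}H^i(B_w)\neq0$, and localize at a minimal prime of its support. There all $Q^i$ have depth at least $2a$, and the cohomology in degrees $<a$ has finite length. The acyclicity lemma \cite[Lemme 1.8]{PS} says that this cohomology vanishes, a contradiction.

So $Q^\bullet$ is a resolution of $K_w=H^a(B_w)$ of length $2a$. At any point $\mathfrak q$ of $P$, the depth of $K_w$ is therefore at least $\hgt\mathfrak q-2a=\dim\cO_{P,\mathfrak q}$. The support of $K_w$ contains $\OO$ by Theorem \ref{bez}(i), so it equals $P$.
\end{proof}

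Taking $H^{2a}$ in \eqref{product} and using (H3), we obtain
\begin{equation}\label{unit}
K_y\otimes_\cA K_d\simeq K_y,\qquad K_d\otimes_\cA K_{y^{-1}}\simeq K_{y^{-1}}\qquad\text{for }y\in\sigma.
\end{equation}

\subsection{The algebra $\Lambda_\sigma$}

\begin{prop}\label{surj}
There is a morphism $\delta\to\IC_d[a]$ in $\cH$ which induces a surjection of bimodules $u:\cA\to K_d$ on $U$.
\end{prop}

\begin{proof}
Since $d=d^{-1}$, (H2) gives a coevaluation morphism $\delta\to\IC_d*\IC_d$. Decompose the target as in (H1). By (H3) and (H4), the component in a summand $\IC_z[i]$ with $z\in\bc$ can be nonzero only if $i=a$. There is exactly one such summand, namely $\IC_d[a]$. Let $u:\cA\to B_d[a]=K_d$ be the image of this component under $\Psi$.

The summands with $z\notin\bc$ vanish on $U$. So on $U$ the coevaluation $\cA\to B_d\star B_d$ factors through $u$. By the zigzag identity, $1\star u:B_d\to B_d\star K_d$ is a split monomorphism.

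Let $L$ be a simple bimodule on an orbit $\OO'\subset P$. Consider the right exact functor $T=K_d\otimes_\cA\bullet$ and the map $u_L=u\otimes1:L\to T(L)$. We show that $u_L$ is surjective.

Tensoring $1\star u$ with $L$ and taking $H^a$, we see that $T(u_L):T(L)\to T^2(L)$ is injective. By $(*)$, the bimodule $T(L)=H^a(B_d\star L)$ is semisimple of finite length. By \eqref{unit}, $T^2(L)\simeq T(L)$. So $T(u_L)$ is an isomorphism, and $T$ kills the cokernel of $u_L$. This cokernel is a sum of simple summands of $T(L)$, so it is enough to check that $T$ kills no such summand $L'$. By Lemma \ref{amplitude} and (H2),
\begin{align*}
0\neq\Hom(T(L),L')&=\Hom(B_d\star L,L'[-a])\\
&=\Hom(L,B_d\star L'[-a])=\Hom(L,H^{-a}(B_d\star L')).
\end{align*}
By $(*)$, $T(L')\simeq H^{-a}(B_d\star L')\ne0$. Thus $u_L$ is surjective.

It follows that $\operatorname{coker}(u)\otimes_\cA\overline{\cA}=0$. By the Nakayama lemma and equivariance, $\operatorname{coker}(u)$ vanishes along $\OO'$. This holds for all $\OO'\subset P$, so $u$ is surjective.
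\end{proof}

We define $\Lambda=\Lambda_\sigma$ to be the quotient algebra $\cA|_U/\ker u$. As a bimodule it is $K_d$.

\begin{cor}\label{center}
The restriction of $\Lambda$ to $\OO$ is the direct image of an Azumaya algebra on a connected $G$-equivariant cover $\widetilde{\OO}_\sigma$ of $\OO$. The center of $\Lambda$ is the structure sheaf of the preimage $\widetilde P$ of $P$ in $\Spec(\CC[\widetilde{\OO}_\sigma])$, and $\Lambda$ is maximal Cohen--Macaulay over it.
\end{cor}

\begin{proof}
On $\cN\setminus\partial\OO$ we have $\Lambda=L_d$, which is a simple bimodule. So $\Lambda$ has no nonzero proper $G$-stable ideals there. It is therefore killed by the ideal of $\OO$, its fiber at $x\in\OO$ is semisimple, and $Z_G(x)$ permutes the simple factors transitively. This gives the cover.

Let $j:\OO\to P$ be the inclusion. The complement of $\OO$ has codimension at least $2$, so Proposition \ref{CM} gives $\Lambda=j_*j^*\Lambda$. The center of $\Lambda$ is then the direct image of $\cO_{\widetilde{\OO}_\sigma}$, which is $\cO_{\widetilde P}$. Since $\widetilde P\to P$ is finite, the last claim also follows from Proposition \ref{CM}.
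\end{proof}

\subsection{Global dimension}
Let $\cD_\Lambda$ be the derived category of $G$-equivariant dg-modules over $\Lambda\otimes^L_{\CC[\fg]}\Lambda^{\op}$ on $U$. Consider its object $R=\Lambda\otimes^L_\cA\Lambda$. By \eqref{product}, $R$ is the sum of its shifted cohomology sheaves as a complex of $\cA$-bimodules. We need a splitting over $\Lambda$, and this is where hard Lefschetz is used.

\begin{prop}\label{split}
In $\cD_\Lambda$ the multiplication map $R\to\Lambda$ has a section, and $\Lambda[2a]$ is a direct summand of $R$.
\end{prop}

\begin{proof}
Apply the functor $\Lambda\otimes^L_\cA\bullet\otimes^L_\cA\Lambda:\cD(U)\to\cD_\Lambda$ to $\Psi(\eta):\cA\to\cA[2]$. We get a morphism $\theta:R\to R[2]$ in $\cD_\Lambda$. Its image in $\cD(U)$ is the morphism $\Psi(1*\eta*1)$ of $R\simeq\Psi(\IC_d*\IC_d)[2a]$.

Consider the triangulated subcategory of $\cH$ generated by the $\IC_z$ with $z\in W_J$ in cells $\le\bc$. By Proposition \ref{CM}, the functor $\Psi(\bullet)|_U[a]$ is $t$-exact on it, for the perverse $t$-structure on the source and the standard one on the target. Hence there are isomorphisms
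\[
H^{i-a}(R)\simeq\Psi\big({}^pH^i(\IC_d*\IC_d)\big)|_U[a],
\]
compatible with $\theta$ and $1*\eta*1$. By \eqref{product}, $R$ lives in degrees $[-2a,0]$. By (H5), $\theta^a$ induces an isomorphism $H^{-2a}(R)\to H^0(R)=\Lambda$. So the composition
\[
H^{-2a}(R)[2a]\to R\xrightarrow{\ \theta^a\ }R[2a]\to\Lambda[2a]
\]
of morphisms in $\cD_\Lambda$ is an isomorphism. Both claims follow.
\end{proof}

\begin{cor}\label{gldim}
For every point $\mathfrak p$ of $P$, the global dimension of $\Lambda_{\mathfrak p}$ is at most $\dim\cO_{P,\mathfrak p}$.
\end{cor}

\begin{proof}
Let $M$ be a $\Lambda_{\mathfrak p}$-module. It has a projective resolution over $\cA_{\mathfrak p}$ of length at most $\hgt\mathfrak p$. So
\[
R_{\mathfrak p}\otimes^L_{\Lambda_{\mathfrak p}}M=\Lambda_{\mathfrak p}\otimes^L_{\cA_{\mathfrak p}}M
\]
is represented by a complex of projective $\Lambda_{\mathfrak p}$-modules in degrees $[-\hgt\mathfrak p,0]$. By Proposition \ref{split}, $M[2a]$ is a summand of it in the derived category of $\Lambda_{\mathfrak p}$. The projective dimension of $M$ is therefore at most $\hgt\mathfrak p-2a=\dim\cO_{P,\mathfrak p}$.
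\end{proof}

The stalks of $\Lambda$ at the points of $\widetilde P$ over $\mathfrak p$ are localizations of $\Lambda_{\mathfrak p}$. So Corollaries \ref{center} and \ref{gldim} imply Theorem \ref{main}(a).

\section{Singularities of $\Spec(\CC[\widetilde{\OO}_\sigma])$}\label{sing}

\subsection{Computing the simple modules}
For $x\in U$ let $K_\sigma(x)\subset K(x)$ be the span of the classes of simple $\Lambda$-modules. It is a permutation representation of $A(x)$, and it is zero if $x\notin P$. The next proposition contains Theorem \ref{main}(b).

\begin{prop}\label{count}
For $x\in U$ we have $K_\sigma(x)\simeq\Hom_{W_J}([\sigma],H^*(\cB_x))$ as representations of $A(x)$.
\end{prop}

\begin{proof}
Let $\mathsf B$ be the quotient of $\CC[W_J]$ by the span of the $C_z$ with $z$ in cells smaller than $\bc$. It is a semisimple algebra, and it acts on $K(x)$ because $x\in U$. The elements $C_y$, $y\in\sigma$, span a left ideal $\mathsf l\simeq[\sigma]$ of $\mathsf B$. The elements $C_{y^{-1}}$ span a right ideal $\mathsf r$. We claim that $K_\sigma(x)=\mathsf rK(x)$.

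Let $y\in\sigma$. By \eqref{unit}, $K_{y^{-1}}$ is a left $\Lambda$-module. So for any $\cA$-module $S$, the cohomology of $B_{y^{-1}}\otimes^L_\cA S$ consists of $\Lambda$-modules. This gives $\mathsf rK(x)\subset K_\sigma(x)$.

Conversely, let $S$ be a simple $\Lambda$-module supported at $x$. By \eqref{unit}, $K_y$ is a right $\Lambda$-module. By Corollary \ref{gldim}, we can define a linear map
\[
\phi:\mathsf l\to K(x),\qquad \phi(C_y)=[K_y\otimes^L_\Lambda S].
\]
For $w\in W_J$, the product $B_w\otimes^L_\cA K_y$ is a complex of $(\cA,\Lambda)$-bimodules. By (H1) and (H3), its cohomology in degree $-i$ is $\bigoplus_{z\in\sigma}K_z^{\oplus h^i_{w,y,z}}$. Tensoring with $S$ over $\Lambda$, we get $C_w\phi(C_y)=\phi(C_wC_y)$. So $\phi$ is $\mathsf B$-linear. Since $\mathsf B$ is semisimple, $C_d\in\mathsf r\cap\mathsf l=\mathsf r\,\mathsf l$. Therefore $[S]=\phi(C_d)\in\mathsf rK(x)$, and the claim is proved.

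The ideal $\mathsf r$ is the image of $\mathsf l$ under $w\mapsto w^{-1}$. Using \eqref{springer}, we obtain
\[
K_\sigma(x)\simeq\mathsf r\otimes_{\mathsf B}K(x)\simeq([\sigma]\otimes H_*(\cB_x))_{W_J}.
\]
The dual of the last space is $\Hom_{W_J}([\sigma],H^*(\cB_x))$, and permutation representations are self-dual.
\end{proof}

\subsection{Smooth points and Kleinian singularities}
Let $\mu:X=\Spec(\CC[\widetilde{\OO}_\sigma])\to\overline{\OO}$ be the natural map.

\begin{lemma}\label{fiber}
Let $x\in P$. The space $\Hom_{W_J}([\sigma],H^i(\cB_x))$ is zero for $i<2a$. For $i=2a$ it is the permutation representation of $A(x)$ on $\mu^{-1}(x)$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the result of applying $\Hom_{W_J}([\sigma],\bullet)$ to the Springer sheaf. It is a semisimple perverse sheaf, and the space in question is its stalk at $x$ in degree $i-\dim\cN$. By Proposition \ref{count}, $\mathcal S|_U$ is supported on $P$, and its restriction to $\OO$ is $\mathcal L[\dim\OO]$, where $\mathcal L$ is the direct image of the constant sheaf on $\widetilde{\OO}_\sigma$.

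So $\mathcal S|_U$ is the sum of $\IC(\OO,\mathcal L)$ and perverse sheaves with smaller support. It has no cohomology in degrees below $-\dim\OO=2a-\dim\cN$, and its cohomology sheaf in that degree is the ordinary direct image $j_*\mathcal L$. Since $X$ is normal, $j_*\mathcal L=\mu_*\CC_X$ on $P$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{geometry}]
Since $\sigma$ is split, $\Lambda=\mathcal{E}nd(M)$ for an equivariant reflexive sheaf $M$ on $\widetilde P$. Let $y\in\mu^{-1}(x)$, let $Z$ be the completed local ring of $X$ at $y$, and let $\widehat M$ be the completion of $M$. The simple $\Lambda$-modules at $y$ correspond to the isomorphism classes of indecomposable summands of $\widehat M$.

(a) By Proposition \ref{count} and Lemma \ref{fiber}, the vanishing condition says that there is exactly one such class for every $y$. Suppose that $M_0$ is the only one at $y$. Then $E=\End_Z(M_0)$ is a local ring of finite global dimension. The $E$-module $M_0$ has a finite free resolution, so $(\operatorname{rk}M_0)^2$ divides $\operatorname{rk}M_0$. Hence $M_0$ has rank $1$, $E=Z$, and $Z$ is regular.

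Conversely, suppose that $Z$ is regular. Then the Cohen--Macaulay module $\End_Z(\widehat M)$ is free. By \cite[Theorem 4.4]{AG}, $\widehat M$ is free, so there is one class.

(b) The preimage in $X$ of the Slodowy slice at $x$ is a disjoint union of Kleinian singularities $\Sigma_y=\CC^2/\Gamma_y$, where $\Gamma_y$ may be trivial. The action map $G\times\Sigma_y\to X$ is smooth and $M$ is equivariant. So $M$ restricts to a reflexive module $M_y$ on the completion of $\Sigma_y$, and $\End(M_y)$ has global dimension $2$. For any reflexive module $N$, the $\End(M_y)$-module $\Hom(M_y,N)$ has depth $2$, and is therefore projective. Thus every indecomposable reflexive module is a summand of $M_y$.

By the McKay correspondence \cite{AV}, the non-free indecomposable reflexive modules correspond canonically to the exceptional curves of $\widetilde{\Sigma}_y$. The reductive centralizer of $x$ acts on the slice and respects this bijection. Hence
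\[
K_\sigma(x)\simeq\CC^{\mu^{-1}(x)}\oplus\bigoplus_yH^2(\widetilde{\Sigma}_y,\CC).
\]
The variety $\cB_x$ has dimension $a+1$ and no odd cohomology. So the first claim follows from Proposition \ref{count} and Lemma \ref{fiber}.

The partial Namikawa space of the leaf through $y$ is the space of monodromy invariants in $H^2(\widetilde{\Sigma}_y,\CC)$, see \cite{Mat}. Since $G$ is simply connected, the fundamental group of this leaf is the stabilizer of $y$ in $A(x)$. Taking $A(x)$-invariants gives the second claim.
\end{proof}

\section{Parahoric subgroups and symplectic duality}\label{dual}

In this section $\sigma=\bc=\{w_J\}$. Then $d=w_J$, $a=\ell(w_J)$ and $U=\cN$.

\begin{proof}[Proof of Theorem \ref{parahoric}]
(a) This follows from Theorem \ref{main}. Indeed, $\dim\OO_J=\dim\cN-2\ell(w_J)=\dim G^\vee/L_J^\vee$, and $H^*(\cB_0)$ is the regular representation of $W$.

(b) Let $\mathcal C_1$ and $\mathcal C_2$ be the left and right hand sides, and let $\mathcal C$ be the category in Theorem \ref{bez}(ii). The projection $\pi:\Fl\to\Fl_J$ is smooth and projective of relative dimension $a$. We have two adjoint pairs $F_k:\mathcal C\rightleftarrows\mathcal C_k:G_k$. The first is $F_1=\pi_!$, $G_1=\pi^!$. In the second, $F_2=\bullet\otimes^L_\cA\Lambda_J$ and $G_2$ is the restriction of scalars.

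Both counits $F_kG_k\to\mathrm{id}$ have natural sections. For $k=1$ this follows from the projection formula and Deligne's theorem \cite{Del} for $\pi$. For $k=2$ it is Proposition \ref{split}. The categories $\mathcal C_k$ have bounded $t$-structures, so they are idempotent complete. Hence $\mathcal C_k$ is the idempotent completion of the full subcategory of objects $F_k(\mathcal F)$. This subcategory is the Kleisli category of the monad $G_kF_k$, so we need to compare the two monads.

The monad $G_1F_1$ is convolution with $\IC_{w_J}[a]$, the dualizing sheaf of the fiber of $\pi$ through the base point. It is an algebra in $\cH$, with multiplication given by the group law of the parahoric subgroup. Its unit spans the one-dimensional space $\Hom(\delta,\IC_{w_J}[a])$, so we may take it to be the morphism of Proposition \ref{surj}. Applying $\Psi$, we get an algebra structure on $\Lambda_J\in\cD(\cN)$ whose unit is the quotient map $u$.

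A morphism $\Lambda_J\star\Lambda_J\to\Lambda_J$ is determined by its effect on $H^0$. Since $u$ is surjective, the unit axiom forces this to be the usual multiplication. Therefore $G_1F_1\simeq G_2F_2$ as monads. We obtain an equivalence $\mathcal C_1\simeq\mathcal C_2$ that commutes with shifts and with the functors $G_k$. By \cite[Theorem 4.1]{Bal}, a triangle in $\mathcal C_k$ is distinguished if and only if its image under $G_k$ is. So the equivalence is triangulated.
\end{proof}

We finish with a numerical observation about the conjectural symplectic duality between Slodowy slices and nilpotent orbit covers, see \cite[Section 9.3]{LMBM} and \cite[Section 7]{Mat}. Choose a semisimple element $s\in G^\vee$ with connected centralizer $L_J^\vee$, and a principal $\mathfrak{sl}_2$-triple in the Lie algebra of $L_J^\vee$. Let $X^\vee$ be the intersection of the corresponding Slodowy slice in $\fg^\vee$ with the nilpotent cone. The element $s$ acts on the slice, and its fixed locus is the Kostant slice of $L_J^\vee$. So for the schematic fixed points we have
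\[
\CC[(X^\vee)^s]\simeq\CC[\mathfrak t^\vee]^{W_J}/(\CC[\mathfrak t^\vee]^W_+),
\]
where $\mathfrak t^\vee$ is a Cartan subalgebra of $\fg^\vee$. This algebra has dimension $|W|/|W_J|$.

When $L_J^\vee$ is a Levi subgroup, it is the cohomology ring of $T^*(G/P)$, as the Hikita conjecture predicts. By Theorem \ref{parahoric}(a), for every $J$ its dimension is the number of simple $\Lambda_J$-modules at $0$. The role of the symmetries of a slice in the duality is left open in \cite{Mat}. This equality suggests that $\Lambda_J$ should be regarded as dual to the slice $X^\vee$ \emph{together with} its symmetry $s$. We prove only the equality of dimensions here.

\begin{thebibliography}{MMMTZ}

\bibitem[AV]{AV} M.~Artin, J.-L.~Verdier, \emph{Reflexive modules over rational double points}, Math. Ann. 270 (1985).

\bibitem[AG]{AG} M.~Auslander, O.~Goldman, \emph{Maximal orders}, Trans. Amer. Math. Soc. 97 (1960).

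\bibitem[Bal]{Bal} P.~Balmer, \emph{Separability and triangulated categories}, Adv. Math. 226 (2011).

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[Bez09]{Bez09} R.~Bezrukavnikov, \emph{Perverse sheaves on affine flags and nilpotent cone of the Langlands dual group}, Israel J. Math. 170 (2009).

\bibitem[Bez16]{Bez16} R.~Bezrukavnikov, \emph{On two geometric realizations of an affine Hecke algebra}, Publ. Math. IH\'ES 123 (2016).

\bibitem[BL]{BL} R.~Bezrukavnikov, I.~Losev, \emph{Dimensions of modular irreducible representations of semisimple Lie algebras}, J. Amer. Math. Soc. 36 (2023).

\bibitem[BM]{BM} R.~Bezrukavnikov, I.~Mirkovi\'c, \emph{Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution}, Ann. of Math. 178 (2013).

\bibitem[CG]{CG} N.~Chriss, V.~Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.

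\bibitem[DLP]{DLP} C.~De Concini, G.~Lusztig, C.~Procesi, \emph{Homology of the zero-set of a nilpotent vector field on a flag manifold}, J. Amer. Math. Soc. 1 (1988).

\bibitem[Del]{Del} P.~Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES 35 (1968).

\bibitem[EW]{EW} B.~Elias, G.~Williamson, \emph{Relative hard Lefschetz for Soergel bimodules}, J. Eur. Math. Soc. 23 (2021).

\bibitem[Fu]{Fu} B.~Fu, \emph{Symplectic resolutions for nilpotent orbits}, Invent. Math. 151 (2003).

\bibitem[FJLS]{FJLS} B.~Fu, D.~Juteau, P.~Levy, E.~Sommers, \emph{Local geometry of special pieces of nilpotent orbits}, preprint, 2023.

\bibitem[JLSY]{JLSY} D.~Juteau, P.~Levy, E.~Sommers, S.~Yu, \emph{Lusztig's special pieces conjecture}, arXiv:2607.15406.

\bibitem[KP82]{KP82} H.~Kraft, C.~Procesi, \emph{On the geometry of conjugacy classes in classical groups}, Comment. Math. Helv. 57 (1982).

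\bibitem[KP89]{KP89} H.~Kraft, C.~Procesi, \emph{A special decomposition of the nilpotent cone of a classical Lie algebra}, Ast\'erisque 173--174 (1989).

\bibitem[Kuz]{Kuz} A.~Kuznetsov, \emph{Lefschetz decompositions and categorical resolutions of singularities}, Selecta Math. 13 (2008).

\bibitem[Los]{Los} I.~Losev, \emph{Deformations of symplectic singularities and orbit method for semisimple Lie algebras}, Selecta Math. 28 (2022).

\bibitem[LMBM]{LMBM} I.~Losev, L.~Mason-Brown, D.~Matvieievskyi, \emph{Unipotent ideals and Harish-Chandra bimodules}, arXiv:2108.03453.

\bibitem[Lus89]{Lus89} G.~Lusztig, \emph{Cells in affine Weyl groups IV}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 36 (1989).

\bibitem[Lus97]{Lus97} G.~Lusztig, \emph{Notes on unipotent classes}, Asian J. Math. 1 (1997).

\bibitem[Lus03]{Lus03} G.~Lusztig, \emph{Hecke algebras with unequal parameters}, CRM Monograph Series 18, Amer. Math. Soc., 2003.

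\bibitem[MMMTZ]{MMMTZ} M.~Mackaay, V.~Mazorchuk, V.~Miemietz, D.~Tubbenhauer, X.~Zhang, \emph{Simple transitive $2$-representations of Soergel bimodules for finite Coxeter types}, Proc. London Math. Soc. 126 (2023).

\bibitem[Mat]{Mat} D.~Matvieievskyi, \emph{On the affinization of a nilpotent orbit cover}, arXiv preprint, 2020.

\bibitem[PS]{PS} C.~Peskine, L.~Szpiro, \emph{Dimension projective finie et cohomologie locale}, Publ. Math. IH\'ES 42 (1973).

\bibitem[Smi]{Smi} M.~Smirnov, \emph{On the derived category of the adjoint Grassmannian of type F}, preprint, 2021.

\bibitem[VdB]{VdB} M.~Van den Bergh, \emph{Non-commutative crepant resolutions}, in: The legacy of Niels Henrik Abel, Springer, 2004.

\end{thebibliography}

\end{document}
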